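# Heat-Bath Dynamics of Random Lipschitz Surfaces: Diffusive Relaxation in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random Lipschitz surface is a uniformly random real function on a box of $\mathbb Z^d$ that vanishes outside the box and changes by at most one along each edge. Its heat-bath dynamics resamples one height at a time, and is expected to relax on the diffusive time scale. We prove that on a box of side $L$ the relaxation time is of order $L^2$, with no logarithmic correction, in every dimension. The main case is $d\ge3$. The difficulty is that a chain of nearly saturated edges can hardly be moved by single-site updates. We control such chains by a Hardy inequality for the surface confined between a floor and a ceiling, and then remove the confinement by a monotone comparison of Feynman–Kac semigroups.

## I. Introduction

Let $\Lambda\subset\mathbb Z^d$ be finite, and let $\phi$ be uniformly distributed among the real functions that vanish off $\Lambda$ and satisfy $|\phi_x-\phi_y|\le1$ for all neighbors $x,y$. This is the *hammock model* of Brascamp, Lieb and Lebowitz [1], a basic example of a random surface with hard constraints. In its *heat-bath dynamics*, also called the Gibbs sampler, each height is replaced at rate one by a uniform point of the interval that its neighbors allow.

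### A. Dynamics of Random Surfaces

Local reversible surface dynamics are expected to relax in time of order $L^2$ on a box of side $L$; see the survey [2]. For $d=1$, Caputo, Labbé and Lacoin [3] found the exact spectral gap for convex potentials of polynomial growth.

Sharp results in higher dimensions are scarce. Ganguly and Gheissari [4] proved cutoff for the Gaussian free field, and the bounds of Ascolani, Lavenant and Zanella [5] give the order $L^2$ for smooth, uniformly convex potentials. Among models with hard constraints, two-dimensional lozenge tilings are the best understood. The time scale $L^2$ was obtained up to logarithms for planar boundary conditions in [6], and up to a factor $L^{o(1)}$ for limit shapes without frozen regions in [7].

### B. The Hammock Model

The hammock potential is neither smooth nor strictly convex, so the above results do not apply to it. The dynamics is coordinate hit-and-run on a polytope, and is therefore covered by the general bounds of Laddha and Vempala [8] and Kook and Vempala [9]. These lose powers of the dimension $|\Lambda|=L^d$ of the polytope. Equilibrium fluctuations of this and related models are studied in [10], [11].

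Our proof uses two recent theorems of convex geometry. One is the logarithmic Brunn–Minkowski inequality for centered bodies of Liu, Sun and Xiong [12], which extends the symmetric case [13]. The other is the logarithmic Sobolev inequality for sub-Gaussian log-concave measures [14]. Together they control the reflected diffusion in the polytope. They do not directly control the heat-bath dynamics, whose steps become arbitrarily short near certain faces.

### C. Contributions

- We show that the relaxation time is of order $L^2$ in every dimension (Theorem 1). To our knowledge, no bound of this order was available for $d\ge3$.
- We prove a Hardy inequality for chains of nearly saturated edges (Theorem 2). Combined with a configuration-dependent partition of unity, it transfers the spectral gap from the diffusion to the heat-bath dynamics of the confined surface.
- We remove the confinement at the cost of a constant factor (Section V-B).

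Several ideas are borrowed. Deriving a spectral gap from the divergence equation is in the spirit of [9]. Floors and ceilings are used in the study of surface dynamics in [6]. Lemma 8 adapts the tree embeddings of Ráth [15], and the passage from a coupling to a gradient bound in Appendix D is the easy direction of Kuwada's duality [16].

### D. Notation

We write $x\sim y$ for neighbors in $\mathbb Z^d$. The symbol $|\cdot|$ denotes Euclidean norm, cardinality or volume, and $|\cdot|_1,|\cdot|_\infty$ are the usual norms. The expectation of $f$ under $\nu$ is $\nu[f]$. The operators $\nabla$, $\operatorname{div}$ and $\partial_x=\partial/\partial\phi_x$ act on functions of the configuration $\phi$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$ and may change between lines.

### E. Structure of the Paper

Section II states the results, and Section III collects the tools. Section IV proves the Hardy inequality. Sections V and VI prove the upper and lower bounds on the relaxation time, and Section VII concludes. The longer auxiliary proofs are in the appendices.

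## II. Problem Setup and Main Results

### A. Model and Assumptions

Throughout, $\Lambda$ is a non-empty subset of $\{1,\dots,L\}^d$. Configurations $\phi\in\mathbb R^\Lambda$ are extended by zero. Let
$$K=\{\phi\in\mathbb R^\Lambda:\ |\phi_x-\phi_y|\le1\text{ for all }x\sim y\text{ in }\mathbb Z^d\},$$
and let $\mu=\mu_\Lambda$ be uniform on $K$. For $H\ge1$, let $\mu_\Lambda^H$ be $\mu_\Lambda$ conditioned on $|\phi|_\infty\le H$.

More generally, for a finite $D\subset\mathbb Z^d$ and $a,b\in\mathbb R^D$, put
$$P(D;a,b)=\{\phi\in\mathbb R^D:\ a\le\phi\le b,\ |\phi_x-\phi_y|\le1\text{ for all }x\sim y\text{ in }D\}.$$
We call the uniform law on this polytope a *Lipschitz measure on $D$* if the interior is non-empty and $b_x-a_x\le2$ whenever $x$ has a neighbor outside $D$. Examples are $\mu_\Lambda$, $\mu_\Lambda^H$, and almost all of their conditional laws given some of the heights.

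For a Lipschitz measure $\nu$, let $\nu_x$ be the conditional expectation given all heights except $\phi_x$. The generator, Dirichlet form and relaxation time of the heat-bath dynamics are
$$\mathcal L_\nu=\sum_x(\nu_x-I),\qquad \mathcal E_\nu(f)=\sum_x\nu[(f-\nu_xf)^2],\qquad t_{\rm rel}(\nu)=\sup_f\frac{\operatorname{Var}_\nu f}{\mathcal E_\nu(f)},$$
where $f$ ranges over the non-constant elements of $L^2(\nu)$.

### B. Overview of Main Results

**Theorem 1.** *For all $d\ge1$, $L\ge1$ and $\Lambda\subseteq\{1,\dots,L\}^d$, we have $t_{\rm rel}(\mu_\Lambda)\le CL^2$. If $\Lambda=\{1,\dots,L\}^d$, then also $t_{\rm rel}(\mu_\Lambda)\ge cL^2$.*

*Proof:* See Sections V and VI. ∎

In discrete time, the Gibbs sampler on the full box therefore has spectral gap of order $L^{-d-2}$. The theorem concerns the spectral gap only, and does not determine the total variation mixing time.

The main estimate concerns the configurations in which single-site updates are ineffective. A *3-path* is a sequence $\gamma=(x_0,x_1,x_2,x_3)$ of distinct sites of $\Lambda$ with $x_{i-1}\sim x_i$. Its increment vector and its *slack* are
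$$T_\gamma=(\phi_{x_i}-\phi_{x_{i-1}})_{i=1}^3,\qquad s_\gamma=\sum_{i=1}^3\big(1-|\phi_{x_i}-\phi_{x_{i-1}}|\big).$$
From now on, set
$$H=\log L,\qquad \pi=\mu_\Lambda^H\ \text{ if }d\ge3,\qquad \pi=\mu_\Lambda\ \text{ if }d\le2.$$
Let $\Omega$ be the interior of the support of $\pi$.

**Theorem 2.** *If $L$ is large enough in terms of $d$, then for every 3-path $\gamma$ and every $F\in W^{1,2}(\Omega)$,*
$$\pi[F^2/s_\gamma^2]\le C\pi[F^2]+CL^2\pi[|\nabla F|^2].\tag{1}$$

*Proof:* See Section IV. ∎

**The role of the dimension.** A monotone coupling gives (1) with $|\Lambda|$ in place of $L^2$. This suffices for $d\le2$, and we include those dimensions because they cost only a few lines. For $d\ge3$, we apply the same estimate in a much smaller box. The floor and ceiling bound the effect of its boundary condition by a power of $\log L$. Subcriticality of high level sets then shows that this effect is bounded, outside an event rare enough to be absorbed by the logarithmic Sobolev inequality.

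## III. Auxiliary Results

### A. Results from the Literature

**Theorem 3** ([12, Theorem 1.1]). *Let $A,B\subset\mathbb R^n$ be convex bodies with centroids at the origin and support functions $h_A,h_B$. For $t\in[0,1]$,*
$$\big|\{x:\langle x,u\rangle\le h_A(u)^{1-t}h_B(u)^t\text{ for all }u\}\big|\ge|A|^{1-t}|B|^t.$$

**Theorem 4** ([14]). *Let $\nu$ be a centered log-concave probability measure with a density on $\mathbb R^n$, satisfying $\nu[e^{\langle\theta,x\rangle}]\le e^{a^2|\theta|^2}$ for all $\theta$. Then $\operatorname{Ent}_\nu(F^2)\le C_0a^2\nu[|\nabla F|^2]$ for smooth compactly supported $F$, where $C_0$ is universal.*

We also use five classical facts.

- **(F1)** If non-negative functions on $\mathbb R^n$ satisfy $f_1(u)f_2(v)\le f_3(u\vee v)f_4(u\wedge v)$, then $\int f_1\int f_2\le\int f_3\int f_4$ [17]. In particular, the uniform law on $P(D;a,b)$ is stochastically increasing in $a$ and $b$.
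- **(F2)** On a bounded convex domain, let $g\in L^2$ have mean zero. The Neumann solution of $-\operatorname{div}\nabla u=g$ lies in $W^{2,2}$, and $\int\|\nabla^2u\|_{\rm HS}^2\le\int g^2$ [18, Sections 3.1–3.2].
- **(F3)** On a bounded convex domain in $\mathbb R^n$, every mean-zero $g\in L^2$ equals $\operatorname{div}\zeta$ for some $\zeta\in W_0^{1,2}$ with $\|\nabla\zeta\|_2\le C'\|g\|_2$. Here $C'$ depends only on $n$ and on an upper bound for the ratio of diameter to inradius [19, Lemma III.3.1].
- **(F4)** The range of a linear functional on a convex body in $\mathbb R^n$ has length at most $2(n+1)$ times its standard deviation under the uniform law [20, Theorem 4.1].
- **(F5)** An isotropic log-concave density on $\mathbb R^3$ is bounded above by a universal constant, and bounded below by a positive universal constant on the centered ball of radius $1/9$ [21, Theorem 5.14].

### B. Small Blocks

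**Lemma 5.** *Every Lipschitz measure $\nu$ on at most $n$ sites satisfies $t_{\rm rel}(\nu)\le C(n)$.*

*Proof:* See Appendix A. ∎

### C. Equilibrium Estimates

**Lemma 6.** *For any $k$ edges and $\epsilon\in(0,1)$, the $\mu$-probability that $|\phi_x-\phi_y|\le\epsilon$ on all of them is at least $\epsilon^k$.*

*Proof:* The vector of increments lies in the unit cube, and has an even log-concave density on a subspace of dimension at most $k$. This density is non-increasing along rays, so the claim follows by scaling. ∎

Let $G_\Lambda$ be the inverse of the lattice Laplacian with Dirichlet boundary conditions on $\Lambda$. Its operator norm is at most $CL^2$. For $d\ge3$, we have $0\le G_\Lambda(x,y)\le C(1+|x-y|)^{2-d}$. The next bound is a fairly direct consequence of Theorem 3.

**Proposition 7.** *For all $\theta\in\mathbb R^\Lambda$, $\mu_\Lambda[e^{\langle\theta,\phi\rangle}]\le\exp(C\langle\theta,G_\Lambda\theta\rangle)$.*

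*Proof:* See Appendix B. ∎

In particular, for $d\ge3$, large $L$ and every $D\subseteq\Lambda$,
$$\mu_D(|\phi_y|>u)\le2e^{-cu^2},\qquad \mu_D(|\phi|_\infty>H/2)\le L^{-2},\qquad \mu_D^H\le2\mu_D.\tag{2}$$
For $X=\langle\theta,\phi\rangle$, symmetry gives $\pi[e^X]-1=\pi[\cosh X-1]\le2(\mu[e^X]-1)$. Hence $\pi[e^X]\le e^{CL^2|\theta|^2}$. Theorem 4 and its linearization now give, in every dimension and for large $L$,
$$\operatorname{Ent}_\pi(F^2)\le CL^2\pi[|\nabla F|^2],\qquad \operatorname{Var}_\pi F\le CL^2\pi[|\nabla F|^2].\tag{3}$$

**Lemma 8.** *Let $d\ge3$. There is $t=t(d)>0$ such that, for all $y$ and $r\ge1$, the $\mu$-probability that $\{x:\phi_x>t\}$ connects $y$ to a site at $\ell_\infty$-distance at least $r$ is at most $Ce^{-c\sqrt r}$.*

*Proof:* See Appendix C. ∎

### D. A Hardy Inequality for Lipschitz Measures

**Proposition 9.** *Let $\nu$ be a Lipschitz measure on $D$, let $\gamma$ be a 3-path in $D$, and suppose that $\operatorname{Cov}_\nu(T_\gamma)\succeq\kappa^2I$ with $\kappa>0$. For smooth $F$,*
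$$\nu[F^2/s_\gamma^2]\le C\kappa^{-6}\big(\nu[F^2]+|D|\,\nu[|\nabla F|^2]\big).$$

*Proof:* See Appendix D. ∎

For an integer $m\ge1$, define
$$B_m=\{x\in\Lambda:|x-x_0|_1<m+4\},\qquad \Phi_m=\{|\phi_y|\le m\text{ whenever }|y-x_0|_1=m+4\}.$$

**Lemma 10.** *(i) $\operatorname{Cov}_\mu(T_\gamma)\succeq cI$.*

*(ii) For $H\ge1$, almost surely on $\Phi_m$, the conditional covariance of $T_\gamma$ under $\mu_\Lambda^H$ given the heights off $B_m$ is at least $cm^{-2d}I$.*

*Proof:* (i) By Lemma 6, with probability at least $c$ all increments on edges meeting $\gamma$ are at most $1/2$ in absolute value. The four heights on $\gamma$ can then be changed freely by up to $1/4$. Apply (F4) to their conditional law given the other heights, and use the law of total covariance.

(ii) On the ball $|x-x_0|_1\le m+4$, truncate $\phi_x$ to $[-u_x,u_x]$, where $u_x=(|x-x_0|_1-4)_+$. On $\Phi_m$, this preserves all constraints and leaves the heights off $B_m$ unchanged. The new configuration vanishes within distance $4$ of $x_0$, so the heights on $\gamma$ can be chosen freely in $[-1/2,1/2]$. Every unit linear functional of $T_\gamma$ thus has a range of length at least $c$ on the conditional polytope. This polytope has dimension at most $Cm^d$, and (F4) applies. ∎

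### E. A Partition of Unity

Let $N_z=\{x\in\Lambda:|x-z|_1\le2\}$. Put $w_x=1+\sum_\gamma s_\gamma^{-2}$, where the sum is over the 3-paths starting in $N_x$.

**Lemma 11.** *On $\{\phi\in K:s_\gamma>0\text{ for all }\gamma\}$ there are locally Lipschitz functions $\chi_z(x)\in[0,1]$, indexed by $z,x\in\Lambda$, such that:*

*(a) $\sum_z\chi_z(x)=1$, and $\chi_z(x)=0$ unless $x\in N_z$;*

*(b) $\chi_z(x)=\chi_z(y)$ whenever $x\sim y$ and $|\phi_x-\phi_y|=1$;*

*(c) $\chi_z(x)$ depends only on heights within $\ell_1$-distance $7$ of $z$, and $|\nabla\chi_z(x)|^2\le Cw_x$ almost everywhere.*

*Proof:* Give each edge $xy$ inside $\Lambda$ the length $1-|\phi_x-\phi_y|$, and let $d_\phi$ be the resulting path pseudometric. Let $\rho_z$ be the minimum of $1$ and the slacks of all 3-paths starting at $z$. Define
$$\eta_z(x)=1-\frac{d_\phi(z,x)\wedge\rho_z}{\rho_z},\qquad \chi_z(x)=\frac{\eta_z(x)}{\sum_{z'}\eta_{z'}(x)}.$$
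The last denominator is at least $\eta_x(x)=1$.

A self-avoiding path from $z$ with three or more edges has length at least $\rho_z$. Hence $d_\phi(z,x)\wedge\rho_z$ is the minimum of $\rho_z$ and the lengths of paths with at most two edges. It follows that $\eta_z$ is supported on $N_z$, depends only on heights within distance $3$ of $z$, and satisfies $|\nabla\eta_z(x)|\le C/\rho_z$. This gives (a) and (c). Property (b) holds because a saturated edge has length zero. ∎

Call a $W^{1,2}$ vector field $\zeta$ on $K$ or $\Omega$ *tangent* if its normal trace vanishes. This means that $\zeta_x=\zeta_y$ on each facet where $|\phi_x-\phi_y|=1$ with $x,y\in\Lambda$, and $\zeta_x=0$ on each facet given by a bound on $\phi_x$ alone. Suppose that $\zeta$ is tangent and $\zeta_x=0$ for $x\notin N_z$. Integrating by parts against smooth functions of the heights off $N_z$ shows that, under the uniform law,
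$$\mathbb E\big[\operatorname{div}\zeta\,\big|\,\phi_{\Lambda\setminus N_z}\big]=0.\tag{4}$$

## IV. Proof of Theorem 2 (Hardy Inequality)

By density and Fatou's lemma, we may take $F$ smooth. For $d\le2$, we have $|\Lambda|\le L^2$, so Proposition 9 and Lemma 10(i) give (1).

Let $d\ge3$. Put $R=L^{1/d}$ and $B=\{x\in\Lambda:|x-x_0|_\infty\le R\}$, so that $|B|\le CL$. Let $\mathcal F$ be generated by the heights off $B$, and let $\kappa^2$ be the smallest eigenvalue of $\operatorname{Cov}_\pi(T_\gamma\mid\mathcal F)$. If $m+4\le R/2$, then Lemma 10(ii) and the law of total covariance give
$$\kappa^2\ge cm^{-2d}\,\pi(\Phi_m\mid\mathcal F).\tag{5}$$

*Step 1: Bound $\kappa$ for every boundary condition.* The event $\Phi_{\lceil H\rceil}$ always holds under $\pi$. Thus (5) gives $\kappa^{-6}\le CH^{6d}$ almost surely.

*Step 2: Bound $\kappa$ for typical boundary conditions.* Take $t$ from Lemma 8. Let $\Xi$ be the union of the connected components of $\{x:\phi_x>t\}$ that meet $\Lambda\setminus B$. Let $D$ consist of the sites of $B$ that are neither in $\Xi$ nor adjacent to it.

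For each fixed $D_0\subseteq B$, the event $\{D=D_0\}$ is determined by the heights off $D_0$. On this event, every site outside $D_0$ that is adjacent to $D_0$ has height at most $t$. By (F1), the conditional law on $D_0$ is dominated by $\mu_{D_0}^H$ shifted upward by $t$.

Fix an integer $m>t$ and a site $y\in\Lambda$ with $|y-x_0|_1=m+4\le R/2$. If $\phi_y>m$ and $y\notin D$, then $y\in\Xi$. Hence (2) gives
$$\pi(\phi_y>m\mid\mathcal F)\le4e^{-c(m-t)^2}+\pi(y\in\Xi\mid\mathcal F).$$
By Lemma 8 and (2), $\pi(y\in\Xi)\le Ce^{-c\sqrt R}$. The same bounds hold for $-\phi$.

There are at most $Cm^d$ such sites $y$. Fix $m=m(d)$ so large that the first terms, summed over $y$ and both signs, total at most $1/4$. By Markov's inequality, the event $\mathcal B=\{\pi(\Phi_m\mid\mathcal F)<1/2\}$ satisfies
$$\pi(\mathcal B)\le Ce^{-c\sqrt R}.\tag{6}$$
Off $\mathcal B$, (5) gives $\kappa\ge c$.

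*Step 3: Absorb the exceptional event.* Apply Proposition 9 to $\pi(\cdot\mid\mathcal F)$ and average:
$$\pi[F^2/s_\gamma^2]\le C\pi[F^2]+CH^{6d}\pi[F^2\mathbf 1_{\mathcal B}]+CH^{6d}L\,\pi[|\nabla F|^2].\tag{7}$$
With $\alpha=c\sqrt R$ as in (6), the entropy inequality and (3) give
$$\alpha\,\pi[F^2\mathbf 1_{\mathcal B}]\le\operatorname{Ent}_\pi(F^2)+\pi[F^2]\log\pi[e^{\alpha\mathbf 1_{\mathcal B}}]\le CL^2\pi[|\nabla F|^2]+C\pi[F^2].$$
Since $H^{6d}\le C\sqrt R\le CL$, substitution into (7) proves (1). ∎

## V. Proof of Theorem 1 (Upper Bound)

Lemma 5 covers bounded $L$, so we assume that $L$ is large.

### A. The Confined Surface

We first show that
$$t_{\rm rel}(\pi)\le CL^2.\tag{8}$$
For $d\le2$, this is already the desired bound.

*Step 1: Solve the Neumann problem.* Let $f\in L^2(\pi)$ have mean zero. Let $u$ be the Neumann solution of $-\operatorname{div}\nabla u=f$ in $\Omega$. The field $\xi=\nabla u$ is tangent. By (F2) and (3),
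$$\sum_x\pi[|\nabla\xi_x|^2]\le\pi[f^2],\qquad \sum_x\pi[\xi_x^2]\le CL^2\pi[f^2].$$
Applying Theorem 2 to each $\xi_x$ gives
$$\sum_x\pi[w_x\xi_x^2]\le CL^2\pi[f^2].\tag{9}$$

*Step 2: Split the field into local pieces.* Put $\zeta^z_x=\chi_z(x)\xi_x$ and $g_z=-\operatorname{div}\zeta^z$. By Lemma 11(c) and (9), each $\zeta^z$ is in $W^{1,2}$. The functions $\chi_z(x)$ are locally Lipschitz up to the relative interior of every facet, so Lemma 11(b) shows that $\zeta^z$ is tangent.

By Lemma 11(a) and (4), $\sum_zg_z=f$ and $\pi[g_z\mid\phi_{\Lambda\setminus N_z}]=0$. Moreover,
$$\sum_z\pi[g_z^2]\le C\sum_x\pi\big[(\partial_x\xi_x)^2+w_x\xi_x^2\big]\le CL^2\pi[f^2].$$

*Step 3: Pass to single-site updates.* By the Cauchy–Schwarz inequality and Lemma 5 on each $N_z$,
$$\pi[f^2]=\sum_z\pi\Big[\big(f-\pi[f\mid\phi_{\Lambda\setminus N_z}]\big)g_z\Big]\le\big(C\mathcal E_\pi(f)\big)^{1/2}\big(CL^2\pi[f^2]\big)^{1/2}.$$
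This proves (8).

### B. Removing the Floor and the Ceiling

Let $d\ge3$, and write $\max\phi=\max_{x\in\Lambda}\phi_x$.

*Step 1: Bound a Feynman–Kac operator.* Let $A=\{\max\phi>H/2\}$. By (2), $\pi(A)\le2L^{-2}$. By (8), there is $\vartheta=cL^{-2}$ such that, for all $f$,
$$\pi[f^2\mathbf 1_A]\le2\operatorname{Var}_\pi f+2\pi(A)\pi[f^2]\le\vartheta^{-1}\mathcal E_\pi(f)+4L^{-2}\pi[f^2].$$
Equivalently, as operators on $L^2(\pi)$,
$$\mathcal L_\pi+\vartheta\mathbf 1_A\preceq\beta I,\qquad \beta=4\vartheta L^{-2}.\tag{10}$$

*Step 2: Transfer the bound to the top layer of the surface.* Fix $b\ge H$. Condition $\mu$ on the event $\{\max\phi\le b\}$, on the set $D=\{x\in\Lambda:\phi_x>b-2H\}$, and on the heights off $D$. When $D\ne\emptyset$, the result is almost surely a Lipschitz measure $\nu$ on $D$. With $A_b=\{\max\phi>b-H/2\}$, we claim that
$$\nu[f^2\mathbf 1_{A_b}]\le\vartheta^{-1}\mathcal E_\nu(f)+4L^{-2}\nu[f^2].\tag{11}$$
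For $D=\emptyset$, the left side is zero.

Let $\phi(t)$ and $\psi(t)$ be the heat-bath processes for $\nu$ and $\pi$. Run them with the same clocks and the same uniform variables, ignoring for $\phi$ the clocks outside $D$. Put $\bar\phi(t)=b-H+\psi(t)$.

The order $\phi(t)\le\bar\phi(t)$ on $\mathbb Z^d$ is preserved by the dynamics:

- Off $\Lambda$, we have $\phi=0\le b-H=\bar\phi$.
- On $\Lambda\setminus D$, we have $\phi\le b-2H\le\bar\phi$.
- At $x\in D$, each process is resampled uniformly from
$$\Big[(b-2H)\vee\big(\max_{y\sim x}h_y-1\big),\ b\wedge\big(\min_{y\sim x}h_y+1\big)\Big],$$
where $h$ is its current configuration. Both endpoints are increasing in $h$.

While the order holds, $\phi(t)\in A_b$ implies $\psi(t)\in A$.

Let $f$ be continuous, with compact support in the interior of the polytope of $\nu$, and with $\nu[f^2]=1$. The maximal configuration for $\pi$ is $\psi^*_x=H\wedge\operatorname{dist}_1(x,\Lambda^c)$. Every configuration for $\nu$ is at most $b-H+\psi^*$. On the support of $f$, this inequality is strict on $\Lambda$, uniformly. Hence there is a neighborhood $U$ of $\psi^*$, with $\pi(U)>0$, such that $\phi\le b-H+\psi$ for all $\phi\in\operatorname{supp}f$ and $\psi\in U$.

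Start $\psi$ from $\pi(\cdot\mid U)$. The Feynman–Kac formula, the coupling and (10) give
$$\big\langle f,e^{t(\mathcal L_\nu+\vartheta\mathbf 1_{A_b})}f\big\rangle_\nu\le\|f\|_\infty^2\,\mathbb E\exp\Big(\vartheta\int_0^t\mathbf 1_A(\psi(s))\,ds\Big)\le\frac{\|f\|_\infty^2}{\pi(U)}e^{\beta t}.$$
By the spectral theorem and Jensen's inequality, the left side is at least $\exp\big(t\langle f,(\mathcal L_\nu+\vartheta\mathbf 1_{A_b})f\rangle_\nu\big)$. Letting $t\to\infty$ proves (11) for these $f$. All the operators are bounded, so (11) extends to $L^2(\nu)$.

*Step 3: Sum over the layers.* Since $\mu_xf$ does not depend on $\phi_x$,
$$\nu[(f-\nu_xf)^2]\le\nu[(f-\mu_xf)^2]\qquad(x\in D).\tag{12}$$
Averaging (11) over the conditioning therefore gives
$$\mu\big[f^2\mathbf 1_{\{b-H/2<\max\phi\le b\}}\big]\le\vartheta^{-1}\sum_x\mu\big[\mathbf 1_{\{b-2H<\phi_x\le b\}}(f-\mu_xf)^2\big]+4L^{-2}\mu[f^2].$$
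Sum this over $b=jH/2$ with $2\le j\le\lceil2L/H\rceil$. There are at most $2L$ terms, and each height belongs to at most four of the intervals $(b-2H,b]$. Repeating the argument for $-\phi$, we obtain
$$\mu\big[f^2\mathbf 1_{\{|\phi|_\infty>H/2\}}\big]\le CL^2\mathcal E_\mu(f)+\frac{16}{L}\mu[f^2].\tag{13}$$

*Step 4: Combine the two regions.* Subtract a constant from $f$ so that $\pi[f]=0$. By (8) and the analogue of (12) for $\pi$,
$$\mu\big[f^2\mathbf 1_{\{|\phi|_\infty\le H\}}\big]\le CL^2\mathcal E_\mu(f).$$
Adding (13) gives $\operatorname{Var}_\mu f\le\mu[f^2]\le CL^2\mathcal E_\mu(f)$ for large $L$. ∎

## VI. Proof of Theorem 1 (Lower Bound)

Let $\Lambda$ be the full box. Since $\mathcal E_\mu(f)\le|\Lambda|\operatorname{Var}_\mu f$, we may assume that $L$ is large. Fix a non-zero smooth function $\Psi$ with compact support in $(0,1)^d$. Put $\psi_x=\Psi(x/L)$ and $f=\langle\psi,\phi\rangle$. Each update interval has length at most $2$, so $\mathcal E_\mu(f)\le CL^d$.

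Proposition 9 with $F=1$ and Lemma 10(i) give $\mu[w_x]\le C$. Hence each field $\chi_z=(\chi_z(x))_x$ is in $W^{1,2}$, and $j_z=-\operatorname{div}\chi_z$ satisfies $\mu[j_z^2]\le C$. By Lemma 11(a), $\sum_zj_z=0$.

If $\psi_z\ne0$, then $z$ is far from $\Lambda^c$, so $\chi_z$ is tangent. By (4) and Lemma 11(c), we then have $\mu[j_zj_{z'}]=0$ whenever $|z-z'|_1>9$. Therefore $j=\sum_z\psi_zj_z$ has mean zero, and
$$\mu[j^2]=-\frac12\sum_{z,z'}(\psi_z-\psi_{z'})^2\mu[j_zj_{z'}]\le CL^{d-2}.$$
Integration by parts and Lemma 11(a) give
$$\mu[fj]=\sum_x\psi_x\,\mu\Big[\sum_z\psi_z\chi_z(x)\Big]\ge|\psi|^2-CL^{d-1}\ge cL^d.$$
By the Cauchy–Schwarz inequality, $\operatorname{Var}_\mu f\ge cL^{d+2}\ge cL^2\mathcal E_\mu(f)$. ∎

## VII. Conclusion

The heat-bath dynamics of the hammock model has relaxation time of order $L^2$ in every dimension. For $d\ge3$, the proof isolates the rigid chains with a partition of unity, controls them by a Hardy inequality under confinement, and treats high excursions one layer at a time.

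Natural remaining questions are (i) whether the mixing time is of order $L^2\log L$, (ii) whether $t_{\rm rel}/L^2$ converges, (iii) whether the upper bound is uniform over all Lipschitz boundary conditions, and (iv) whether an analogous bound holds on every graph of bounded degree.

## Appendix A: Proof of Lemma 5 (Small Blocks)

Let $P=P(D;a,b)$ be the support of $\nu$. It is closed under pointwise minima and maxima, so it has a least element $m$ and a greatest element $M$. Put $r_x=M_x-m_x>0$. Every site is joined within $D$, by fewer than $n$ edges, to a site with a neighbor outside $D$. Thus $r_x\le2n$.

For each ordered pair $x\sim y$ in $D$, consider
$$\psi=m\vee\big(M_y-\operatorname{dist}_D(y,\cdot)\big)\in P.$$
We have $\psi_y=M_y$ and $\psi_x=m_x\vee(M_y-1)$. Since $M_x\le M_y+1$ and $m_x\le m_y+1$,
$$1-\psi_x+\psi_y=2\wedge(1+M_y-m_x)\ge(r_x\vee r_y)/n.$$
Let $p$ be the average of $m$, $M$ and all these configurations $\psi$. Then
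$$p+c(n)\prod_x[-r_x,r_x]\ \subseteq\ P\ \subseteq\ p+\prod_x[-r_x,r_x].$$

Rescaling the coordinates does not change $t_{\rm rel}$. After dividing the $x$-th coordinate by $r_x$, (F3) applies with a constant depending only on $n$. Write a mean-zero $f$ as $\operatorname{div}\zeta$ with $\zeta\in W_0^{1,2}$. Then $\nu_x(\partial_x\zeta_x)=0$, and so
$$\nu[f^2]=\sum_x\nu[(f-\nu_xf)\,\partial_x\zeta_x]\le C(n)\,\mathcal E_\nu(f)^{1/2}\nu[f^2]^{1/2}.\qquad∎$$

## Appendix B: Proof of Proposition 7 (Sub-Gaussian Bound)

List the constraints defining $K$ as $|\delta_e\phi|\le1$. There is one functional $\delta_e\phi=\phi_x-\phi_y$ for each edge inside $\Lambda$, and one functional $\delta_e\phi=\phi_x$ for each site with a neighbor outside $\Lambda$. No two are proportional. Put
$$Q(v)=\sum_e(\delta_ev)^2\ge c\langle v,G_\Lambda^{-1}v\rangle,\qquad K(h)=\{\phi:|\delta_e\phi|\le h_e\text{ for all }e\}.$$

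**Each constraint carries mass.** For each $e$, there is a vector $\zeta$ of bounded support with $\delta_e\zeta=1$ and $|\delta_{e'}\zeta|\le1/2$ for $e'\ne e$. For an edge $xy$, take $\frac12(\mathbf 1_x-\mathbf 1_y)$. For a site $x$, take the value $1$ at $x$ and $1/2$ at its neighbors in $\Lambda$.

By Lemma 6, with probability at least $c$ we have $|\delta_{e'}\phi|\le1/4$ whenever $\delta_{e'}\zeta\ne0$. The line through such a $\phi$ in direction $\zeta$ meets $K$ in the whole segment $|\delta_e|\le1$. Conditioning on this line gives
$$\mu(|\delta_e\phi|>1-\epsilon)\ge c\epsilon\qquad(0\le\epsilon\le1).$$

Let $0<h_e\le1$. The Bonferroni inequality now gives, as $t\downarrow0$ with $\Lambda$ and $h$ fixed,
$$\mu(K(h^t))\le1+ct\sum_e\log h_e+O(t^2).$$
Theorem 3, applied to $K$ and $K(h)$, gives $\mu(K(h^t))\ge\mu(K(h))^t$. Comparing first-order terms yields
$$|K(h)|\le|K|\prod_eh_e^{\,c}.\tag{14}$$

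**Convolution powers.** For $N\ge2$ and $v$ in the interior of $K$, let
$$A_v=\Big\{(\phi^1,\dots,\phi^N):\ \sum_k\phi^k=0,\ v+\phi^k\in K\text{ for all }k\Big\}.$$
Measure volume in the first $N-1$ blocks of coordinates, so that $|A_v|=\mathbf 1_K^{*N}(Nv)$. Permutation invariance places the centroid of $A_v$ at the origin. Also, $A_{-v}=-A_v$.

On $A_v$ we have $\pm\delta_e\phi^k\le1\mp\delta_ev$. Apply Theorem 3 to $A_v$ and $A_{-v}$ with $t=1/2$. In the resulting body, every $\phi^k$ belongs to $K(h)$ with $h_e=\sqrt{1-(\delta_ev)^2}$. By (14),
$$\mathbf 1_K^{*N}(Nv)\le|K(h)|^{N-1}\le|K|^{N-1}e^{-c(N-1)Q(v)}.$$
Consequently,
$$\mu[e^{\langle\theta,\phi\rangle}]^N=\frac{N^{|\Lambda|}}{|K|^N}\int_K\mathbf 1_K^{*N}(Nv)\,e^{N\langle\theta,v\rangle}dv\le N^{|\Lambda|}\exp\Big(\frac{CN^2}{N-1}\langle\theta,G_\Lambda\theta\rangle\Big).$$
Take $N$-th roots and let $N\to\infty$. ∎

## Appendix C: Proof of Lemma 8 (High Level Sets)

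We may assume $r\ge8$. Let $n$ be the largest integer with $2\cdot4^n\le r$. Suppose that the component $\Gamma$ of $y$ in $\{\phi>t\}$ reaches distance $r$. By connectedness, for every $p\in\Gamma$ and $j\le n$, there is $p'\in\Gamma$ with $|p-p'|_\infty=4^j$.

Start from $\{y\}$. For $j=n,n-1,\dots,1$, replace each current point $p$ by such a pair $p,p'$. Call the final set $S$. The number of possible outcomes is at most
$$\prod_{j=1}^n(3\cdot4^j)^{d\,2^{n-j}}\le e^{C2^n}.$$

Two final points that split at stage $j$ are at distance at least $4^j-2\sum_{i<j}4^i\ge4^j/3$. Hence $|S|=2^n$. Each final point splits from $2^{j-1}$ others at stage $j$. Since $d\ge3$,
$$\langle\mathbf 1_S,G_\Lambda\mathbf 1_S\rangle\le C2^n\Big(1+\sum_{j\ge1}2^j4^{-j}\Big)\le C2^n.$$
By Proposition 7, a given outcome $S$ satisfies $\sum_{x\in S}\phi_x>t2^n$ with probability at most $e^{-ct^22^n}$. For large $t=t(d)$, the union bound gives $e^{-2^n}\le e^{-c\sqrt r}$. ∎

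## Appendix D: Proof of Proposition 9 (Hardy Inequality for Lipschitz Measures)

Let $P$ be the support of $\nu$, and let $q$ be the log-concave density of $T=T_\gamma$. We reduce the inequality to three dimensions.

**A coupling.** We claim that for $\tau,\tau'$ in the interior of the support of $q$, the laws $\nu(\cdot\mid T=\tau)$ and $\nu(\cdot\mid T=\tau')$ admit a coupling with
$$|\phi-\phi'|_\infty\le C|\tau-\tau'|.\tag{15}$$

For $\eta\in\mathbb R^4$, let $Z(\eta)$ be the volume of the section of $P$ on which the heights along $\gamma$ equal $\eta$. If $\phi,\phi'\in P$ and $\alpha\ge0$, then $(\phi-\alpha)\vee\phi'$ and $\phi\wedge(\phi'+\alpha)$ belong to $P$. Thus (F1) gives
$$Z(\eta)Z(\eta')\le Z\big((\eta-\alpha)\vee\eta'\big)\,Z\big(\eta\wedge(\eta'+\alpha)\big).$$
For vectors $\sigma\le\sigma'$ and scalars $h_1<h_2$, take $\eta=h_2+\sigma'$, $\eta'=h_1+\sigma$ and $\alpha=h_2-h_1$. This yields
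$$Z(h_2+\sigma')Z(h_1+\sigma)\le Z(h_1+\sigma')Z(h_2+\sigma).$$
Hence the law on $\mathbb R$ with density proportional to $h\mapsto Z(h+\sigma)$ is stochastically decreasing in $\sigma$. Adding a constant to $\sigma$ only translates this law. Its quantiles are therefore 1-Lipschitz in $\sigma$ for the norm $|\cdot|_\infty$.

Given $T=\tau$, the height $\phi_{x_0}$ has this law with $\sigma=(0,\tau_1,\tau_1+\tau_2,\tau_1+\tau_2+\tau_3)$. Coupling it by quantiles gives (15) on $\gamma$.

Now sample the remaining heights one at a time, again by quantiles. Suppose that the heights already chosen differ by at most $\delta$. By (F1), each of the two conditional laws is dominated by the other shifted upward by $\delta$. The next heights thus also differ by at most $\delta$. This proves (15).

Define
$$u(\tau)=\nu[F^2\mid T=\tau]^{1/2}.$$
By (15), $|\phi-\phi'|\le C\sqrt{|D|}\,|\tau-\tau'|$. Minkowski's inequality and the smoothness of $F$ show that $u$ is Lipschitz, with
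$$|\nabla u(\tau)|^2\le C|D|\,\nu\big[|\nabla F|^2\mid T=\tau\big]\quad\text{almost everywhere}.\tag{16}$$

**The three-dimensional inequality.** The density $q$ is supported in $[-1,1]^3$. By (F5), $\sup q\le C\kappa^{-3}$, and $q\ge c\sup q$ on a ball $O$ of radius $\kappa/9$. Log-concavity implies that $q\ge c\,q(\tau)$ on every segment joining $\tau$ to $O$.

Let $u_O$ be the Lebesgue average of $u$ on $O$. Integrate $\nabla u$ along these segments, and average over the endpoint in $O$. In polar coordinates around $\tau$, this gives
$$\sqrt{q(\tau)}\,|u(\tau)-u_O|\le C\kappa^{-3}\int_{\mathbb R^3}\frac{|\nabla u(z)|\sqrt{q(z)}}{|z-\tau|^2}\,dz.$$

In $\mathbb R^3$, convolution with $|z|^{-2}$ is a constant multiple of $(-\Delta)^{-1/2}$. The classical Hardy inequality $\big\|v/|\cdot-\sigma|\big\|_2\le2\|\nabla v\|_2$ therefore gives, for every $\sigma\in\mathbb R^3$,
$$\int\frac{(u-u_O)^2}{|\tau-\sigma|^2}\,q\,d\tau\le C\kappa^{-6}\int|\nabla u|^2q\,d\tau.$$
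The constant part satisfies
$$u_O^2\int\frac{q}{|\tau-\sigma|^2}\,d\tau\le\frac{C\sup q}{|O|}\int_Ou^2\,d\tau\le C\kappa^{-3}\int u^2q\,d\tau.$$

Finally, $s_\gamma^{-2}\le\sum_{\sigma\in\{-1,1\}^3}|T-\sigma|^{-2}$. Summing the last two bounds over these eight points, and using (16) and $\kappa\le1$, proves the proposition. ∎

## References

[1] H. J. Brascamp, E. H. Lieb, and J. L. Lebowitz, "The statistical mechanics of anharmonic lattices," *Bull. Inst. Internat. Statist.*, vol. 46, 1975.

[2] F. L. Toninelli, "(2+1)-dimensional interface dynamics: mixing time, hydrodynamic limit and anisotropic KPZ growth," arXiv:1711.05571.

[3] P. Caputo, C. Labbé, and H. Lacoin, "Spectral gap and cutoff phenomenon for the Gibbs sampler of ∇φ interfaces with convex potential," arXiv:2007.10108.

[4] S. Ganguly and R. Gheissari, "Cutoff for the Glauber dynamics of the lattice free field," arXiv:2108.07791.

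[5] F. Ascolani, H. Lavenant, and G. Zanella, "Entropy contraction of the Gibbs sampler under log-concavity," arXiv:2410.00858.

[6] P. Caputo, F. Martinelli, and F. L. Toninelli, "Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach," arXiv:1101.4190.

[7] B. Laslier and F. Toninelli, "The mixing time of the lozenge tiling Glauber dynamics," arXiv:2207.01444.

[8] A. Laddha and S. Vempala, "Convergence of Gibbs sampling: coordinate hit-and-run mixes fast," arXiv:2009.11338.

[9] Y. Kook and S. S. Vempala, "Spectral gaps of hit-and-run and coordinate hit-and-run," arXiv:2608.16878.

[10] P. Miłoś and R. Peled, "Delocalization of two-dimensional random surfaces with hard-core constraints," *Comm. Math. Phys.*, vol. 340, 2015.

[11] A. Magazinov and R. Peled, "Concentration inequalities for log-concave distributions with applications to random surface fluctuations," *Ann. Probab.*, vol. 50, 2022.

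[12] Y. Liu, Q. Sun, and G. Xiong, "The centered logarithmic Brunn–Minkowski inequality," arXiv:2610.10152.

[13] OpenAI, "The logarithmic Brunn–Minkowski conjecture," preprint, github.com/openai/math, Sept. 2026.

[14] OpenAI, "A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures," preprint, github.com/openai/math, Sept. 2026.

[15] B. Ráth, "A short proof of the phase transition for the vacant set of random interlacements," *Electron. Commun. Probab.*, vol. 20, 2015.

[16] K. Kuwada, "Duality on gradient estimates and Wasserstein controls," *J. Funct. Anal.*, vol. 258, 2010.

[17] S. Karlin and Y. Rinott, "Classes of orderings of measures and related correlation inequalities. I," *J. Multivariate Anal.*, vol. 10, 1980.

[18] P. Grisvard, *Elliptic Problems in Nonsmooth Domains*. Pitman, 1985.

[19] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed. Springer, 2011.

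[20] R. Kannan, L. Lovász, and M. Simonovits, "Isoperimetric problems for convex bodies and a localization lemma," *Discrete Comput. Geom.*, vol. 13, 1995.

[21] L. Lovász and S. Vempala, "The geometry of logconcave functions and sampling algorithms," *Random Structures Algorithms*, vol. 30, 2007.
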